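\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbf}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\ep}{\varepsilon}
\newenvironment{parts}{\begin{enumerate}[\upshape (a)]}{\end{enumerate}}

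\begin{document}

\title{Wavefront sets for classical $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an orthogonal, unitary, symplectic or metaplectic group over a finite extension of $\Q_p$, with $p$ arbitrary. We determine the wavefront set of every irreducible smooth $G$-representation $\pi$, together with the leading coefficients of its local character expansion. The answer is a formula without signs. Its ingredients are the restriction to the Weyl group of the graded Hecke algebra module of $\pi$, and chains of supercuspidal representations linked by the root number conditions of Gan, Gross and Prasad.

We also compute the dimension of the generalized Whittaker model of $\pi$ for every nilpotent orbit of good parity, which for unitary groups means for every nilpotent orbit. The main tool is a theory of highest derivatives for classical groups. For a fixed partial cuspidal support, the highest Bessel or Fourier--Jacobi descent of $\pi$ is irreducible, it is given by an explicit operation on Hecke algebra modules, and it generates all lower descents by parabolic induction.
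\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Near the identity, the character of an irreducible smooth representation $\pi$ of a reductive $p$-adic group is a linear combination $\sum c_{\mc O}(\pi)\hat\mu_{\mc O}$ of Fourier transforms of nilpotent orbital integrals. The rational orbits which are maximal among those with $c_{\mc O}(\pi)\neq0$, for the closure order in the $p$-adic topology, form the wavefront set $\WF(\pi)$. It determines the Gelfand--Kirillov dimension of $\pi$ and its largest generalized Whittaker models. For $\GL_n$ the wavefront set was found by M{\oe}glin and Waldspurger \cite{MoWa}, from the highest derivatives of Zelevinsky \cite{Zel}.

In this paper we compute $\WF(\pi)$, and the $c_{\mc O}(\pi)$ with $\mc O\in\WF(\pi)$, for all irreducible representations of the following groups over a finite extension $F$ of $\Q_p$:
\begin{itemize}
\item full orthogonal groups;
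\item unitary groups for a quadratic extension $E/F$;
\item symplectic groups and their metaplectic double covers.
\end{itemize}
The groups need not be quasi-split, and there is no condition on $p$, on the depth of $\pi$ or on its exponents. Our starting point is the description of their representations by Hecke algebras, due to Heiermann \cite{Hei} and matched with enhanced $L$-parameters by Aubert, Moussaoui and Solleveld \cite{AMS}.

Let us recall what is known. M{\oe}glin \cite{Moe} showed that the wavefront orbits of classical groups are special. For large $p$, Waldspurger \cite{Wal2,Wal3} computed them for the anti-tempered and the tempered unipotent representations of $\mathrm{SO}_{2n+1}$. Ciubotaru, Mason-Brown and Okada \cite{CMO} treated unipotent representations with real infinitesimal character. A general upper bound was conjectured in \cite{HLLS}, see \cite{AtCi} for recent progress. Tsai \cite{Tsa} found a representation of a unitary group whose wavefront set meets two geometric orbits, so no formula of the kind known for $\GL_n$ can hold in general.

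Closest to our results is the work of Jiang, Liu and Zhang \cite{JLZ}, which builds on \cite{JiZh}. For $\pi$ with a \emph{generic} $L$-parameter, they conjecture that $\WF(\pi)$ is obtained by repeatedly applying the Gan--Gross--Prasad recipe to the enhanced parameter. There are results of this type over $\R$ \cite{JLLMZ} and over finite fields \cite{Wan}. We take the idea of consecutive descents from these papers. The recipe does not apply to non-generic parameters, and we are not aware of any earlier formula, proven or conjectural, for arbitrary $\pi$.\\

We now describe our results. An irreducible representation $\pi$ is a subquotient of some $\rho_1\nu^{x_1}\times\cdots\times\rho_n\nu^{x_n}\rtimes\sigma$. Here $\nu=|\det|$, the $x_i$ are real, $\rho_i$ is a unitary supercuspidal representation of $\GL_{d_{\rho_i}}$ and $\sigma$ is a supercuspidal representation of a smaller classical group. One calls $\sigma$ the partial cuspidal support of $\pi$. We write $|\sigma|$ for the dimension of the underlying formed space. To $\pi$ corresponds a simple module $\bigotimes_\rho M_\rho$ of a tensor product of graded Hecke algebras, of ranks $n_\rho$. The factor for a self-dual $\rho$ is an algebra $\HH_{n_\rho}(m)$ of type $B$, where $\rho\nu^m\rtimes\sigma$ is reducible. The other factors have type $A$. Let $W_k$ be the Weyl group of type $B_k$, respectively the symmetric group $\mf S_k$. For $\ep=\pm1$, let $\sgn_\ep$ be the character of $W_k$ which is the sign on $\mf S_k$ and equals $\ep$ on the sign change of a coordinate.

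A \emph{block} is a formed space $S$ with a nilpotent element of its Lie algebra that has just one Jordan block. It defines a Bessel or Fourier--Jacobi descent functor $D_S$, which lowers the dimension of the formed space by $\dim S$. We call supercuspidal representations $\sigma,\sigma'$ \emph{linked} if their enhanced parameters satisfy the Gan--Gross--Prasad condition. We allow $|\sigma'|\geq|\sigma|$. A linked pair determines a sign $\ep_\rho$ for each self-dual $\rho$, again by root numbers (Section \ref{sec:cusp}).

\begin{thmintro}\label{thm:A}
\textup{(see Theorem \ref{thm:descent})}\\
Let $\pi$ be irreducible with partial cuspidal support $\sigma$, and let $\sigma'$ be linked to $\sigma$. Let $\kappa_\rho$ be the largest $k$ such that $M_\rho$ contains the character $\sgn_{\ep_\rho}$ of $W_k$, and put
$\lambda=|\sigma|-|\sigma'|+2\sum_\rho d_\rho\kappa_\rho$. The summand of $D_S\pi$ with partial cuspidal support $\sigma'$ is
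\begin{parts}
\item zero, if $\dim S>\lambda$;
\item an irreducible representation $\pi^-$, if $\dim S=\lambda$. Its Hecke algebra module is $\bigotimes_\rho\Hom_{W_{\kappa_\rho}}(\sgn_{\ep_\rho},M_\rho)$, with all exponents shifted by $1/2$;
\item a nonzero quotient of $\tau\rtimes\pi^-$ for a smooth $\GL_j$-representation $\tau$, if $\dim S=\lambda-2j<\lambda$.
\end{parts}
\end{thmintro}

Consider a nilpotent element which is an orthogonal sum of blocks $S_1,\dots,S_r$, of dimensions $\mb p=(p_1\geq\cdots\geq p_r)$. A \emph{chain} is a sequence $\mb s=(\sigma_0=\sigma,\sigma_1,\dots,\sigma_r)$ of supercuspidal representations, such that $\sigma_i$ is linked to $\sigma_{i-1}$ with respect to $S_i$ and $|\sigma_r|=0$. It provides signs $\ep_{\rho,1},\dots,\ep_{\rho,r}$. Let $b_i(M_\rho)$ be the maximum of $k_1+\cdots+k_i$, over all $k_1,\dots,k_i\geq0$ such that $M_\rho$ contains the character $\sgn_{\ep_{\rho,1}}\boxtimes\cdots\boxtimes\sgn_{\ep_{\rho,i}}$ of $W_{k_1}\times\cdots\times W_{k_i}$. We define $\lambda(\pi,\mb s)\in\Z^r$ by
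\begin{equation}\label{eq:lambda}
\lambda_1+\cdots+\lambda_i=|\sigma_0|-|\sigma_i|+2\sum\nolimits_\rho d_\rho\, b_i(M_\rho),
\end{equation}
and we order $\Z^r$ by comparing partial sums.

\begin{thmintro}\label{thm:B}
\textup{(see Theorem \ref{thm:whittaker})}\\
Let $\mc O$ be the orbit of a sum of blocks as above. For every irreducible $\pi$, the generalized Whittaker model satisfies
\[
\dim\Wh_{\mc O}(\pi)=\begin{cases}
\infty&\text{if }\lambda(\pi,\mb s)>\mb p\text{ for some chain }\mb s,\\
\#\{\mb s:\lambda(\pi,\mb s)=\mb p\}&\text{otherwise.}
\end{cases}
\]
\end{thmintro}

For unitary groups this covers all nilpotent orbits. For the other groups an orbit $\mc O$ may have, besides blocks $S_1,\dots,S_r$, pairs of Jordan blocks of sizes $q_1,q_1,\dots,q_l,q_l$ of the other parity. Given a chain for $S_1,\dots,S_r$, extend each sequence of signs by $l$ pairs $(+,-)$. Put
\begin{equation}\label{eq:N}
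N_{\mc O}(\pi)=\sum_{\mb s}\sum_{(k_{\rho,i})}\prod_\rho\dim\Hom_{\prod_iW_{k_{\rho,i}}}\big(\boxtimes_{i=1}^{r+2l}\sgn_{\ep_{\rho,i}},M_\rho\big)\ \in\ \Z_{\geq0}\cup\{\infty\}.
\end{equation}
The inner sum runs over the arrays of non-negative integers with $\sum_ik_{\rho,i}=n_\rho$ and
\[
|\sigma_{i-1}|-|\sigma_i|+2\sum_\rho d_\rho k_{\rho,i}=p_i\quad(i\leq r),\qquad
\sum_\rho d_\rho(k_{\rho,r+2j-1}+k_{\rho,r+2j})=q_j\quad(j\leq l).
\]
Our main result is:

\begin{thmintro}\label{thm:C}
\textup{(see Theorem \ref{thm:WF})}\\
For every irreducible $\pi$, the wavefront set $\WF(\pi)$ consists of the maximal orbits $\mc O$ with $N_{\mc O}(\pi)\neq0$. For these orbits $c_{\mc O}(\pi)=N_{\mc O}(\pi)$.
\end{thmintro}

Thus the problem separates into an arithmetic and an algebraic part. The chains depend only on $\sigma$, and they are described by root numbers of Jordan blocks. The Weyl group multiplicities in $M_\rho$ do not involve $F$, and they are given by Kazhdan--Lusztig theory. In this sense Theorem \ref{thm:C} expresses $\WF(\pi)$ in terms of the enhanced $L$-parameter of $\pi$, see Paragraph \ref{par:parameters}. As in \cite{JLZ}, the root number conditions are part of the answer, and we do not attempt to solve them in closed form.\\

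The paper is set up as follows. Section \ref{sec:descents} contains the computations with unipotent groups, and Section \ref{sec:Hecke} those with Hecke algebras. In Section \ref{sec:cusp} we identify the descent to a supercuspidal representation with a sign idempotent. Theorem \ref{thm:A} is proven in Section \ref{sec:comparison}, and Theorems \ref{thm:B} and \ref{thm:C} in Section \ref{sec:WF}.

The difficult statement is Theorem \ref{thm:A}.c. Lower descents have infinite length, and they cannot be ignored, because different orbits in $\WF(\pi)$ can have different largest parts. We reduce that statement to descents into a group of relative rank one over $\sigma'$, and we treat those by commutative algebra over the Bernstein centre. For $\GL_n$, the description of derivatives by sign idempotents is due to Chan and Savin \cite{ChSa1}, and a counterpart of Theorem \ref{thm:A}.c is Chan's asymmetry between left and right derivatives \cite{Cha}.

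\section{Descents for classical groups}\label{sec:descents}

Let $E$ be $F$ or a quadratic extension of $F$, and let $V$ be a nondegenerate $\pm$-hermitian space over $E$. We denote by $G(V)$ its isometry group. When $V$ is symplectic, $G(V)$ may also be the metaplectic group, and then we only consider genuine representations. Unipotent subgroups lift canonically to that cover. We fix a nontrivial character $\psi$ of $F$, and use its Weil index in the usual way to identify genuine and linear representations of general linear subgroups.

For a totally isotropic $X\subset V$ we write $V=X\oplus V_0\oplus X^*$. Let $r_X$ be the normalized Jacquet functor for the stabilizer of $X$, with values in representations of $\GL(X)\times G(V_0)$. Normalized parabolic induction is written $\times$ and $\rtimes$. We put $\nu=|\det|_E$, and $\rho^\vee$ denotes the conjugate-dual of a $\GL_d(E)$-representation $\rho$. A $G(V)$-representation is called supercuspidal if it is irreducible and killed by all $r_X$ with $X\neq0$. In particular $\rO(1,1)$ has no supercuspidal representations. By the Bernstein decomposition every smooth representation is a direct sum $Y=\bigoplus_\sigma Y^\sigma$, where all irreducible subquotients of $Y^\sigma$ have partial cuspidal support $\sigma$.

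\subsection{Blocks and generalized Whittaker models}\

Let $f\in\mf g=\mf g(V)$, and let $h$ be a cocharacter for which $f$ has weight $-2$. We write $\mf g_i$ for the weight spaces. Via the trace form and $\psi$, the element $f$ defines a character $\psi_f$ of $\exp\mf g_{\geq2}$ and a symplectic form on $\mf g_1$. Let $\omega$ be the irreducible representation of $U=\exp\mf g_{\geq1}$ that lies over $\psi_f$. The degenerate Whittaker model of $\pi$ is
\[
\Wh_{h,f}(\pi)=(\pi\otimes\omega^\vee)_U\cong\pi_{\exp(\mf l\oplus\mf g_{\geq2}),\psi_f},
\]
where $\mf l\subset\mf g_1$ is any Lagrangian. When $h$ comes from an $\mf{sl}_2$-triple, this is the generalized Whittaker model $\Wh_{\mc O}(\pi)$ for the orbit $\mc O$ of $f$.

\begin{thm}\label{thm:MW}
\textup{(M{\oe}glin--Waldspurger \cite{MoWa}; \cite{Var} for $p=2$; \cite{Pat} for covers)}\\
Let $\pi$ be irreducible, and let $\mc O$ be the orbit of $f$.
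\begin{parts}
\item If $\Wh_{h,f}(\pi)\neq0$, then $\mc O$ lies in the closure of an orbit in $\WF(\pi)$.
\item If $\mc O\in\WF(\pi)$, then $\dim\Wh_{h,f}(\pi)=c_{\mc O}(\pi)$.
\end{parts}
\end{thm}

Measures are normalized as in \cite{MoWa}. For $\rO(V)$, the orbits and the character expansion are those of the restriction to $\mathrm{SO}(V)$.

Let $(S,f)$ be a block of dimension $p$, and suppose that $V=S\perp V'$. An $\mf{sl}_2$-triple decomposes $S$ in lines $S_a$ of weights $a=p-1,p-3,\dots,1-p$. We define the descent
\[
D_S\pi=(\pi\otimes\omega^\vee)_U ,
\]
for the cocharacter of this triple. It is a smooth $G(V')$-representation, and $D_S$ is exact. For odd $p$, $\omega$ is a character. For even $p$ we have $\mf g_1=S_1\otimes V'$, and $G(V')$ acts on $\omega$ by the Weil representation. Then $D_S$ interchanges symplectic and metaplectic groups, while for unitary groups it depends on a splitting character, which we fix. Here and below we use $\mf g(V)=\mf g(S)\oplus\mf g(V')\oplus(S\otimes V')$.

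By adding $j$ hyperbolic planes to $S$ and prolonging $f$ at both ends, we obtain a block $S^{[j]}$ of dimension $p+2j$, unique up to isomorphism. The blocks obtained in this way from one block of dimension 1 or 2 form a \emph{tower}.

We shall use exchanges of unipotent subgroups, as in \cite{GRS,GGS}. Suppose that a Heisenberg group, with transversal Lagrangians $\mc X$ and $\mc Y$, acts smoothly on a space $T$ with central character $\psi$. By the Stone--von Neumann theorem $T\cong C_c^\infty(\mc X)\otimes T_{\mc Y}$. Hence there is a natural isomorphism $T_{\mc X}\cong T_{\mc Y}\otimes|\det_{\mc X}|$, equivariant for automorphisms that normalize $\mc X$ and $\mc Y$. We say that we exchange $\mc X$ for $\mc Y$.

\begin{lem}\label{lem:stages}
Let $\mc O$ be the orbit of an orthogonal sum of blocks $S_1,\dots,S_r$, of weakly decreasing dimensions. Then $\Wh_{\mc O}(\pi)\cong D_{S_r}\cdots D_{S_1}\pi$.
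\end{lem}
\begin{proof}
Write $V=S\perp V'$, where $S$ is the first block and $p=\dim S$. Let $\mc O'$ be the orbit in $\mf g(V')$ formed by the other blocks. By induction it suffices to prove $\Wh_{\mc O}(\pi)\cong\Wh_{\mc O'}(D_S\pi)$. The weight spaces $V'_b$ for $\mc O'$ satisfy $|b|\leq p-1$. Choose Lagrangians $\mf l'\subset\mf g(V')_1$ and $\mf l_0\subset S_1\otimes V'_0$, where the subscripts are now weights. For $0<\theta<1$ put
\[
\mf c_\theta=\mf g(S)_{\geq2}\oplus\mf l'\oplus\mf g(V')_{\geq2}\oplus\mf l_0\oplus\bigoplus\nolimits_{a+\theta b>1}S_a\otimes V'_b .
\]
The bracket of two summands $S_a\otimes V'_b$ with $a+\theta b\geq1$ lies in $\mf g(S)_{\geq2}\oplus\mf g(V')_{>2}$. It can only have a component in $\mf g(S)_2$ if both summands lie on the line $a+\theta b=1$, with opposite $b$. So $\mf c_\theta$ is a Lie algebra, and $\psi_f$ is a character of $\exp\mf c_\theta$.

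For small $\theta$, the coinvariants of $\pi$ for $(\exp\mf c_\theta,\psi_f)$ are $\Wh_{\mc O'}(D_S\pi)$. Indeed, $\mf l_0\oplus(S_1\otimes V'_{>0})$ is a Lagrangian in $S_1\otimes V'$ which is stable under $\mf g(V')_{\geq1}$.

When $\theta$ increases past a critical value, the summands on the line with $b<0$ are replaced by those with $b>0$. On that line $2-p\leq a\leq p$, so $a$ is a weight of $S$ if and only if $2-a$ is one. Then $f$ pairs $S_a\otimes V'_b$ perfectly with $S_{2-a}\otimes V'_{-b}$. The replacement is therefore an exchange, and the coinvariants do not change.

For $\theta$ near 1 we have $\mf c_\theta=\mf l\oplus\mf g_{\geq2}$, where $\mf l=\mf l'\oplus\mf l_0\oplus\bigoplus_{b<0}S_{1-b}\otimes V'_b$. This $\mf l$ is isotropic, and by the same symmetry it has half the dimension of $\mf g_1$. So we arrive at $\Wh_{\mc O}(\pi)$.
\end{proof}

\subsection{Jacquet modules of descents}\

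Let $\Gamma_j$ be the compactly induced Gelfand--Graev representation of $\GL_j(E)$. The next result is a local form of the tower property of descents \cite{GRS}. If a group $X$ acts on a space $K$, we write $K(X)$ for the kernel of $K\to K_X$.

\begin{prop}\label{prop:filtration}
Let $V=S\perp V'$ and let $X\subset V'$ be totally isotropic of dimension $k$. There is a character $\eta=\eta^\vee$ of $E^\times$, independent of $X$ and constant along the tower of $S$ and the Witt tower of $G(V)$, such that the following holds.
\begin{parts}
\item There is a natural filtration $r_XD_S\pi=K_0\supset K_1\supset\cdots\supset K_k\supset K_{k+1}=0$ with
\[
K_j/K_{j+1}\cong\big(\xi_j\otimes D_{S^{[j]}}r_{X'}\pi\big)\times\Gamma_j .
\]
Here $X'\subset X$ has codimension $j$, $\xi_j$ is a character of $\GL(X')$ and $\xi_0=(\eta\circ\det)\nu^{1/2}$. We denote the projection $K_0\to K_0/K_1$ by $c_X$.
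\item The action of $\GL(X)$ on $K_0$ extends to $\GL(X)\ltimes X$, and \textup{(a)} is the Bernstein--Zelevinsky filtration for this mirabolic group.
\item Let $X_1\subset X$, and pass to the Jacquet module for this flag. There $K_0(X_1)$ and $\ker c_{X_1}$ have the same image, and $c_X$ becomes the composition of $c_{X_1}$ and $c_{X/X_1}$.
\end{parts}
\end{prop}
\begin{proof}
Write $V'=X\oplus V'_0\oplus X^*$ and $p=\dim S$. Let $\exp\mf u_0$ and $\omega_0$ be the group and the representation attached to $S$ in $G(S\perp V'_0)$. Let $\mf n$ be the nilradical of the stabilizer of $X$ in $\mf g(V')$. For $2\leq a\leq p+1$ with $a\equiv p+1$ mod 2, consider the Lie algebra
\[
\mf c_a=\mf u_0\oplus\mf n\oplus(S_{>2-a}\otimes X)\oplus(S_{\geq a}\otimes X^*).
\]
Brackets that involve one of the last three summands have their $\mf u_0$-component in $\mf g(S)_{\geq4}\oplus(S_{\geq2}\otimes V'_0)$, where $\omega_0$ is trivial. So $\omega_0$ extends to $\exp\mf c_a$, trivially on those summands. Put $T_a=(\pi\otimes\omega_0^\vee)_{\exp\mf c_a}$.

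For odd $p$, $T_2$ is the unnormalized Jacquet module of $D_S\pi$. For even $p$ we use the mixed model, in which $\omega$ is induced from $\omega_0$ along the isotropic subspace $S_1\otimes X$. It shows that this Jacquet module is $T_3$, twisted by $(\eta\circ\det)\nu^{-1/2}$. Here $\eta$ comes from the action of $\GL(X)$ in that model: it is quadratic if $E=F$, and is given by the splitting character otherwise. For odd $p$ we put $\eta=1$.

Exchanging $S_a\otimes X^*$ for $S_{2-a}\otimes X$ gives $T_a\cong\nu^{-1}\otimes T_{a+2}$. The square roots of the modular characters for $X\subset V$ and for $X\subset V'$ differ by $\nu^{p/2}$. Altogether the exponent of $\nu$ is $p/2-(p-1)/2=1/2$.

The algebra $\mf c_{p+1}$ contains the nilradical of the stabilizer of $X$ in $\mf g(V)$, except for the summand $S_{1-p}\otimes X\cong X$. That summand acts on $T_{p+1}$, commuting with $G(V'_0)$, and this gives the mirabolic action. We apply \cite[\S3.5]{BeZe} and restrict to $\GL(X)$. The $j$-th subquotient is induced from $\Gamma_j$ and the $(j+1)$-th derivative of $T_{p+1}$. That derivative is formed by adding to $\mf c_{p+1}$ the summand $S_{1-p}\otimes X$ and the nilradical in $\mf{gl}(X)$ of a maximal flag from $X'$ to $X$, with the character that prolongs $f$ along this flag. The resulting group and character are those of $D_{S^{[j]}}r_{X'}$. This proves (a) and (b).

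For (c), write $X=X_1\oplus X_2$. Add $\Hom(X_2,X_1)$ to the above Lie algebras, and use separate indices $a_1\geq a_2$ for $X_1$ and $X_2$. The exchanges for $X_1$ and for $X_2$ take place in Heisenberg groups whose actions commute. Hence all admissible orders of performing them give the same isomorphism. Alternating them gives the construction for $X$. If instead we first perform all exchanges for $X_1$, we obtain the action of $S_{1-p}\otimes X_1$ that defines $c_{X_1}$. It commutes with the remaining exchanges, which on its coinvariants are those that define $c_{X/X_1}$.
\end{proof}

We call a $G(V')$-homomorphism $q:D_S\pi\to Y$ \emph{primitive} if $r_Xq$ factors through $c_X$ for all $X$. By part (c), the induced map $\xi_0\otimes D_Sr_X\pi\to r_XY$ is then primitive as well.

\begin{lem}\label{lem:primitive}
Suppose that, for every $X\neq0$, the map $r_Xq$ vanishes on the bottom piece $K_k=\Gamma_k\boxtimes D_{S^{[k]}}\pi$, where $k=\dim X$. Then $q$ is primitive.
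\end{lem}
\begin{proof}
We use induction on $k$, and show by descending induction on $j\geq1$ that $r_Xq$ kills $K_j$. Suppose that $j<k$ and that $K_{j+1}$ is killed. The representation $K_j/K_{j+1}$ consists of sections over the Grassmannian of subspaces $X'\subset X$ of codimension $j$. On the fibre at $X'$, the vector group $X$ acts through nontrivial characters of $X/X'$.

Fix $X_1\subset X$ of dimension $j$. The sections supported on the open cell $X'\cap X_1=0$ have no $X_1$-coinvariants, so they lift to $K_0(X_1)$. By Proposition \ref{prop:filtration}.c and the induction hypothesis, they map to zero in the Jacquet module of $Y$ for the flag $X_1\subset X$. By second adjointness, a homomorphism from a parabolically induced representation is determined by its effect on this part of the Jacquet module. Hence $K_j$ is killed.
\end{proof}

By second adjointness, each bottom piece gives a homomorphism to $D_S\pi$ from the representation induced from $\Gamma_k\boxtimes D_{S^{[k]}}\pi$ along the opposite parabolic subgroup. Let $D_S^\circ\pi$ be the sum of the images, for $k\geq1$. Lemma \ref{lem:primitive} says that
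\begin{equation}\label{eq:primitive}
D_S\pi/D_S^\circ\pi\text{ is the largest primitive quotient of }D_S\pi .
\end{equation}

\section{Graded Hecke algebras of classical type}\label{sec:Hecke}

Let $W_n$ be the Weyl group of type $B_n$, with transpositions $s_{ij}$, simple transpositions $s_i=s_{i,i+1}$ and sign changes $t_j$. Put $t=t_1$. For $m\in\R$, the graded Hecke algebra $\HH_n(m)$ is $\C[x_1,\dots,x_n]\otimes\C[W_n]$, with cross relations
\[
tx_1+x_1t=2m,\qquad s_ix_i-x_{i+1}s_i=1 .
\]
Further $t$ commutes with $x_j$ for $j>1$, and $s_i$ commutes with $x_j$ for $j\neq i,i+1$. Omitting $t$ gives the algebra $\HH_n^A$, and in that case $W_n$ means $\mf S_n$. We write $\HH_n$ for either algebra. Its centre is $\C[x_1,\dots,x_n]^{W_n}$. For the filtration by polynomial degree, the associated graded algebra is $\C[x_1,\dots,x_n]\rtimes W_n$. The substitution $t\mapsto-t$ identifies $\HH_n(m)$ with $\HH_n(-m)$. Finite dimensional modules are assumed to have real weights.

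\subsection{Relation with $p$-adic groups}\

For a unitary supercuspidal $\GL_{d_\rho}(E)$-representation $\rho$, we call $\{\rho\nu^x:x\in\R\}$ the \emph{line} of $\rho$, and its elements \emph{letters}. From each pair $\rho\not\cong\rho^\vee$ we choose one member. The index $\rho$ will run through these and through the self-dual representations.

\begin{thm}\label{thm:Hecke}
Let $\sigma$ be supercuspidal.
\begin{parts}
\item For $\rho\cong\rho^\vee$, the representation $\rho\nu^x\rtimes\sigma$ is reducible for a unique $x\geq0$. It has two inequivalent constituents, which we label $L_+$ and $L_-$ in either order. The Jacquet module of $L_\pm$ is $\rho\nu^{\pm m_\rho}\boxtimes\sigma$, with $|m_\rho|=x$.
\item Consider the finite length representations whose cuspidal supports consist of $\sigma$ and $n_\rho$ letters from each line $\rho$. They form a category which is equivalent, by a functor $\pi\mapsto M(\pi)$, to the finite dimensional modules of
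\[
\HH=\bigotimes\nolimits_{\rho\cong\rho^\vee}\HH_{n_\rho}(m_\rho)\otimes\bigotimes\nolimits_{\rho\not\cong\rho^\vee}\HH^A_{n_\rho}.
\]
The element $t$ acts on $M(L_\pm)$ by $\pm1$. The completions of the Bernstein centre are identified with those of the centre of $\HH$.
\item The same holds for Levi subgroups. Parabolic induction, and the summands of Jacquet modules in these categories, correspond to induction and restriction for parabolic subalgebras. The $x_i$ act by the exponents of the letters, and the general linear factor takes the last variables. Generalized Steinberg representations correspond to modules on which $\mf S_n$ acts by the sign.
\end{parts}
\end{thm}

This is the description by affine Hecke algebras from \cite{Hei}, \cite[\S3 and \S5]{AMS} and, for metaplectic groups, \cite{HeWu}. It is combined with Lusztig's reduction theorems \cite{Lus1}, see also \cite[Theorem B]{Sol2}. The algebra $\HH_n(0)$ is that of type $D_n$, extended by the diagram automorphism. For $\rho\not\cong\rho^\vee$, the module $r_X\pi$ also has summands in which $\GL(X)$ carries $k'$ letters from $\rho$ and $k''$ letters from $\rho^\vee$. By the geometric lemma, their classes are obtained by restriction to $\HH^A_{k''}\otimes\HH^A_{n_\rho-k'-k''}\otimes\HH^A_{k'}$, after dualizing the first factor.

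\begin{lem}\label{lem:K0}
\begin{parts}
\item For $n\geq1$, restriction from $\HH_n$ to $\HH_1\otimes\C[x_2,\dots,x_n]$ is injective on Grothendieck groups.
\item Consider an additive function of finite dimensional $\HH_n$-modules. Suppose that it is constant on every family obtained by inducing the real central twists of one module of a parabolic subalgebra. Then it depends only on the restriction to $W_n$.
\end{parts}
Both statements extend to tensor products of such algebras.
\end{lem}
\begin{proof}
(a) We follow the proof of linear independence of weight characters in \cite[\S4]{BaCi}, which covers type $A$. Use induction on $n$, and let $\sum a_M[M]$ be in the kernel, with the $M$ simple and distinct and all $a_M\neq0$. By the Langlands classification \cite{Eve}, \cite[\S2]{KrRa}, each $M$ has a parameter $\mu_M$ in the closed dominant chamber and a simple Langlands datum $M_0$, for the parabolic subalgebra determined by $\mu_M$. The Langlands retractions of the weights of $M$ are at most $\mu_M$, and the weight spaces where equality holds make up $M_0$.

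If some $\mu_M$ is nonzero, pick a maximal one, say $\mu$. Isolating the weights with retraction $\mu$, we find that $\sum_{\mu_M=\mu}a_M[M_0]$ lies in the analogous kernel for a proper parabolic subalgebra. That contradicts the induction hypothesis. So all the $M$ are tempered. The involution $x_i\mapsto-x_i$, $w\mapsto\det(w)w$ preserves the kernel, so they are also anti-tempered, and all their weights are zero.

For $m\neq0$ the principal series with weight 0 is simple, by Kato's criterion \cite[\S2]{KrRa}, so there is just one such $M$. For $m=0$ that criterion for $D_n$ shows that there are two, induced from the characters $t=\pm1$, $x_i=0$. They have equal dimension, and $t$ has opposite nonzero traces on them. In both cases the sum must be empty.

(b) Standard modules span the Grothendieck group, and each lies in a family with a tempered module. So we may replace any class by a combination of simple tempered modules, without changing the value of the function or the restriction to $W_n$. These restrictions are linearly independent by \cite[Theorem 6.5]{Sol1}.
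\end{proof}

\subsection{Highest descents of modules}\

Fix a sign $\ep$. Let $e_k\in\C[W_k]$ be the idempotent for $\sgn_\ep$, where $W_k$ acts on the first $k$ coordinates. We put $e_{n+1}=0$. For $j>k$ let $e_{k,j}$ be the analogous idempotent for the coordinates $1,\dots,k,j$. We let $W_{n-k}$ act on the last $n-k$ coordinates. In the proofs we may and will assume $\ep=-1$.

The next lemma is the triangular decomposition of a twisted Yangian, transported along the Schur--Weyl duality of \cite{CGM,Lu}. We only need its classical limit.

\begin{lem}\label{lem:PBW}
Write $\HH=\HH_n$, with centre $Z$. For $j>k$ let $X_j\in x_j+\C[W_n]$ be any element that commutes with $W_k$. Then
\begin{parts}
\item $e_k\HH e_{k+1}=\sum_{j>k,\,a\geq0}X_j^a\,e_{k,j}\HH e_{k+1}$;
\item $e_k\HH e_k=Z\,\C[x_{k+1},\dots,x_n]\,\C[W_{n-k}]\,e_k+e_k\HH e_{k+1}\HH e_k$.
\end{parts}
\end{lem}
\begin{proof}
The right hand sides are contained in the left hand sides. By induction on the degree, it suffices to prove the opposite inclusions in $\mc A=\C[x_1,\dots,x_n]\rtimes W_n$, with $X_j=x_j$. After twisting by $\det$, we may assume that the idempotents belong to trivial characters.

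Let $\mc V$ have a basis $v_0,v_1^\pm,\dots,v_n^\pm$, and let $\Z/2$ fix $v_0$ and interchange $v_j^+$ and $v_j^-$. (In type $A$, omit $\Z/2$ and the $v_j^-$.) The $\mc A$-module $T=\C[x_1,\dots,x_n]\otimes\mc V^{\otimes n}$ has
\[
\End_{\mc A}(T)=(\mf a^{\otimes n})^{\mf S_n},\qquad\mf a=(\C[x]\otimes\End\,\mc V)^{\Z/2}.
\]
As we are in characteristic zero, this algebra is a quotient of the enveloping algebra $U(\mf a)$. Grade $T$ by the number of factors $v_0$. That gives $\mf a=\mf a_{-1}\oplus\mf a_0\oplus\mf a_1$. By the Poincar\'e--Birkhoff--Witt theorem, the degree 1 part of $U(\mf a)$ lies in $U(\mf a)\mf a_1$, and the degree 0 part lies in $U(\mf a_0)+U(\mf a)\mf a_1$.

The vector $u_k=v_0^{\otimes k}\otimes v_{k+1}^+\otimes\cdots\otimes v_n^+$ generates a direct summand $\mc Au_k\cong\mc Ae_k$ of $T$. Let $k'\in\{k,k+1\}$ and $h\in e_k\mc Ae_{k'}$. Then some endomorphism of $T$ of degree $k'-k$ sends $u_k$ to $hu_{k'}$. Now $\mf a_1u_k\subset\sum_{j>k}\C[x_j]e_{k,j}T$, and this space is stable under $\End_{\mc A}(T)$. Projecting to $\mc Au_{k+1}$, we obtain (a).

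The projection of $U(\mf a_0)u_k$ to $\mc Au_k$ lies in
\[
\C[x_1,\dots,x_k]^{W_k}\,\C[x_{k+1},\dots,x_n]\,\C[W_{n-k}]\,u_k .
\]
Since $\C[x_1,\dots,x_k]^{W_k}\subset Z\,\C[x_{k+1},\dots,x_n]$ and $e_{k,j}$ is conjugate to $e_{k+1}$, this gives (b).
\end{proof}

\begin{prop}\label{prop:minus}
Let $M$ be an $\HH_n(m)$-module with $e_{k+1}M=0$. Then $W_{n-k}$ and the elements $y_i=x_{k+i}+1/2$ make $e_kM$ into an $\HH_{n-k}(m-\ep/2)$-module. If $M$ is simple, then $e_kM$ is simple or zero. The same holds for $\HH_n^A$ and $\HH^A_{n-k}$.
\end{prop}
\begin{proof}
Put $j=k+1\leq n$. The only relation that is not evident is the one between $t_j$ and $y_1$. Let $J$ be the sum of the $2k$ reflections $s_{ij}$ and $t_js_{ij}t_j$ with $i\leq k$. The cross relations give
\[
t_jx_j+x_jt_j=2m-t_jJ .
\]
The element $(1-t_j-J)e_k$ is a multiple of $e_{k+1}$, so $J=1-t_j$ on $e_kM$. Hence $t_jy_1+y_1t_j=2m+1$ there, as required. If $M$ is simple, then $e_kM$ is simple or zero over $e_k\HH_ne_k$, and we conclude by Lemma \ref{lem:PBW}.b.
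\end{proof}

For a simple $M$, let $\kappa$ be the largest $k$ with $e_kM\neq0$. We call the simple module $M^-=e_\kappa M$ the highest descent of $M$ for the sign $\ep$.

Now fix signs $\ep_1,\ep_2,\dots$ For a nonzero $W_n$-module $M$, let $b_i(M)$ be the largest value of $k_1+\cdots+k_i$ such that $M$ contains the character $\sgn_{\ep_1}\boxtimes\cdots\boxtimes\sgn_{\ep_i}$ of $W_{k_1}\times\cdots\times W_{k_i}$. The Mackey formula shows that
\begin{equation}\label{eq:Mackey}
b_i\big(\ind_{W_n}^{W_{n+j}}M\big)\leq b_i(M)+j .
\end{equation}

\begin{lem}\label{lem:width}
Let $M$ be a simple $\HH_n$-module. Let $\kappa_1,\kappa_2,\dots$ be the numbers that appear when we take successive highest descents, for the signs $\ep_1,\ep_2,\dots$ Then $b_i(M)=\kappa_1+\cdots+\kappa_i$. If this sum equals $n$, then the corresponding character of $W_{\kappa_1}\times\cdots\times W_{\kappa_i}$ has multiplicity one in $M$.
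\end{lem}
\begin{proof}
Write $b'$ for the function attached to $\ep_2,\ep_3,\dots$ Then $b_i(M)$ is the maximum of $k+b'_{i-1}(e_kM)$ over $k\leq\kappa_1$. By averaging over $W_n$, we can lift the $x_j$ equivariantly to elements $X_j\in\HH_n$. For $k<\kappa_1$ we have $M=\HH_ne_{k+1}M$, so Lemma \ref{lem:PBW}.a gives $e_kM=\sum_{j,a}X_j^ae_{k,j}M$. Thus $e_kM$ is a quotient of a sum of copies of $\ind_{W_{n-k-1}}^{W_{n-k}}e_{k+1}M$. By \eqref{eq:Mackey}, the maximum is attained at $k=\kappa_1$. The formula follows by induction. The multiplicity space in the last claim is a simple module of $\HH_0=\C$.
\end{proof}

\section{Descent to a supercuspidal representation}\label{sec:cusp}

In this section and the next we fix a tower of blocks, a Witt tower of groups $G(V)$, and the Witt tower of the groups $G(V')$ with $V=S\perp V'$. We quote the local Gan--Gross--Prasad theorem for tempered representations.

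\begin{thm}\label{thm:GGP}
For irreducible tempered representations $\pi,\pi'$ of any two groups in these Witt towers, there is a number $\mu(\pi,\pi')\in\{0,1\}$ with the following properties.
\begin{parts}
\item If $V=S\perp V'$ with $S$ in the tower, then $\mu(\pi,\pi')=\dim\Hom_{G(V')}(D_S\pi,\pi')$.
\item It does not change when $\pi$ or $\pi'$ is replaced by an irreducible representation $\tau\rtimes\pi$ or $\tau\rtimes\pi'$, where $\tau$ is a product of square-integrable representations with unitary unramified twists in general position.
\item It equals 1 if and only if the enhancements of $\pi$ and $\pi'$ are the characters defined by the symplectic root numbers of the tensor product of their $L$-parameters.
\end{parts}
\end{thm}

The recipe (c), and the reduction to blocks of minimal size, are in \cite[\S15--19]{GGP}. The proofs are in \cite{Wal1,AtGa} for orthogonal groups, in \cite{Beu,GaIc} for unitary groups and in \cite{Ato} for symplectic and metaplectic groups. They rest on the local Langlands correspondence for these groups, whose status is discussed in \cite[\S2]{AMS}. Part (b) can be read off from the recipe, and it defines $\mu$ when $\dim V\leq\dim V'$. Our proofs only use (a) and (b).

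Let $\sigma'$ be a supercuspidal $G(V')$-representation, with $V=S\perp V'$. It is projective, so
\[
w(\pi)=\Hom_{G(V')}(\sigma',D_S\pi)
\]
is an exact functor. We use this notation for all $V$ in the Witt tower with $\dim V>|\sigma'|$.

\begin{lem}\label{lem:constant}
The dimension of $w$ is constant on every family of representations parabolically induced from the unramified twists of a fixed finite length representation. In particular
$\dim w(\delta_1\times\cdots\times\delta_a\rtimes\pi)=\mu(\pi,\sigma')$
for all essentially square-integrable $\delta_i$ and all irreducible tempered $\pi$.
\end{lem}
\begin{proof}
Regard the family as one representation $\Pi$ over the coordinate ring $R$ of the torus of unramified characters. Let $U_0$ be a maximal unipotent subgroup which contains $U$. Unramified characters are trivial on unipotent subgroups. Hence the subquotients of the Bruhat filtration of $\Pi|_{U_0}$ have the form $R\otimes_\C\pi_0$. It follows that $D_S\Pi$ is a free $R$-module. Its direct summand $\sigma'\otimes w(\Pi)$ is projective, so the fibres of $w(\Pi)$ have constant dimension. The last claim follows from Theorem \ref{thm:GGP}, applied to a unitary twist in general position.
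\end{proof}

Supercuspidal representations $\sigma$ and $\sigma'$ are \emph{linked} if $\mu(\sigma,\sigma')=1$. If they are not linked, then $(D_S\pi)^{\sigma'}=0$ for all irreducible $\pi$ with partial cuspidal support $\sigma$, by Lemma \ref{lem:constant} and Proposition \ref{prop:filtration}. From now on we suppose that they are linked.

Let $\rho\cong\rho^\vee$, and let $L_\pm$ be as in Theorem \ref{thm:Hecke}.a. At least one of them is tempered. We say that $\sigma'$ \emph{selects} a tempered $L_\pm$ if $\mu(L_\pm,\sigma')=1$, and that it selects a non-tempered $L_\pm$ if it does not select the other constituent. By Lemma \ref{lem:constant} and additivity, exactly one constituent $L_{\ep_\rho}$ is selected. Moreover $w(\tau\rtimes L_{-\ep_\rho})=0$ for every product $\tau$ of letters. This defines the sign $\ep_\rho$.

For a family $\mb k=(k_\rho)$, let $e_{\mb k}\in\HH$ be the product over $\rho$ of the idempotents $e_{k_\rho}$ for these signs. The next result generalizes the description of Iwahori-spherical Bessel models in \cite{ChSa2}.

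\begin{prop}\label{prop:w}
Put $\mb n=(n_\rho)$, and suppose that $w$ is defined on the category of Theorem \ref{thm:Hecke}.b. On that category there is a natural isomorphism $w(\pi)\cong e_{\mb n}M(\pi)$.
\end{prop}
\begin{proof}
An exact linear functor from finite length modules to finite dimensional vector spaces is pro-represented by a projective object. So it is determined by its dimensions on the simple modules, and it suffices to compare dimensions. By Lemmas \ref{lem:constant} and \ref{lem:K0}.b, $\dim w(\pi)$ depends only on the restriction of $M(\pi)$ to the Weyl group.

We may assume that all $\ep_\rho=-1$. There is a homomorphism $\HH_b(m)\to\C[\mf S_b]$ with $t\mapsto1$, $s_i\mapsto s_i$ and $x_1\mapsto m$. It turns each irreducible $\mf S_b$-representation $\alpha$ into a module $M_\alpha$. Consider the modules induced from one $M_\alpha$ and several Steinberg modules of type $A$. Their restrictions span the rational representation ring of $W_n$. Indeed, the sum of these rings is the ring of symmetric functions in two sets of variables $\mb x,\mb y$. The $M_\alpha$ give the Schur functions of $\mb x$, and the Steinberg modules give the elementary symmetric functions of $\mb x\cup\mb y$.

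It therefore suffices to check tensor products of such induced modules. If all $\alpha$ are empty, both dimensions are 1, by Lemma \ref{lem:constant} and Frobenius reciprocity. Otherwise the representation is a subquotient of some $\tau\rtimes L_+$, and both dimensions are 0.
\end{proof}

Put $\rho'=(\eta\circ\det)\rho$. We use the same definition of selection in the opposite direction: $\sigma$ selects a tempered constituent $L'$ of the reducible representation $\rho'\nu^x\rtimes\sigma'$ if $\mu(\sigma,L')=1$, and a non-tempered one if it does not select the other. To recognize this constituent we need an elementary fact. Let $R$ be the coordinate ring of a complex torus, and let $J\neq0$ be a countably generated torsion-free $R$-module. Then
\begin{equation}\label{eq:general}
J\otimes_R\C_\chi\neq0\text{ for all }\chi\text{ outside a countable union of hypersurfaces.}
\end{equation}
Indeed, $J$ has a nonzero quotient inside the fraction field of $R$, whose generators can be evaluated at such $\chi$. Note that $\chi$ can be taken unitary.

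Write $\HH_1(m')=\C[y]\oplus\C[y]t$ for the algebra of $(\rho',\sigma')$. The element $\varphi=yt-m'$ satisfies
\begin{equation}\label{eq:phi}
\varphi y=-y\varphi,\qquad\varphi^2=m'^2-y^2 .
\end{equation}
We also recall that each supercuspidal Bernstein component of $\Gamma_d$ is free of rank one over the Bernstein centre, as a Hecke algebra module \cite{BuHe}.

\begin{lem}\label{lem:backward}
Let $\Pi=\rho_1\chi_1\times\cdots\times\rho_a\chi_a\rtimes\sigma$ be the family of all unramified twists of some letters, over its coordinate ring $R$. Suppose that $D_S\Pi$ is a representation of the group of $\rho'\rtimes\sigma'$.
\begin{parts}
\item Exactly one constituent is selected by $\sigma$.
\item Let $L'$ be one of the two constituents. If there is a nonzero $R$-linear homomorphism $D_S\Pi\to L'\otimes J$ with $J$ torsion-free, then $\sigma$ selects $L'$.
\end{parts}
\end{lem}
\begin{proof}
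For unitary $\chi$ in general position, $\Pi_\chi$ is irreducible and tempered, and has no letter in the line $\rho$. Complete $D_S\Pi_\chi$ at the cuspidal support of $L'$. Only the bottom piece in Proposition \ref{prop:filtration} contributes, so the resulting $\HH_1(m')$-module is free of rank one over the completion of $\C[y]$ at $\{\pm m'\}$.

Exactly one constituent is a quotient of such a module. For $m'=0$, reduce modulo $y$. For $m'\neq0$, \eqref{eq:phi} shows that exactly one of the two maps $\varphi$ between the parts at $m'$ and $-m'$ fails to be surjective. By Theorem \ref{thm:GGP}, a constituent is a quotient if and only if $\sigma$ selects it. This proves (a). For (b), apply \eqref{eq:general} to the image of the homomorphism.
\end{proof}

\section{Comparison of descents}\label{sec:comparison}

We keep the linked pair $\sigma,\sigma'$. For each self-dual $\rho$, we label the constituents for $(\rho',\sigma')$ so that
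\begin{equation}\label{eq:label}
\sigma\text{ selects }L'_{-\ep_\rho}.
\end{equation}
Let $m'_\rho$ be the exponent of $L'_+$. In the proofs we assume that all $\ep_\rho=-1$, so that $\sigma$ selects $L'_+$.

\subsection{Descents with one letter}\

Fix $\mb n$ and a line $\rho$ with $n_\rho=k+1$. Let $S$ be the block for which $D_S$ lands in the group of $\rho'\rtimes\sigma'$, and assume that it exists. In this paragraph we abbreviate $e_{\mb n}$ to $e_{k+1}$, and we write $e_k$ for the idempotent obtained from it by lowering $n_\rho$ to $k$. We also write $m=m_\rho$ and $m'=m'_\rho$.

\begin{prop}\label{prop:rankone}
Let $\pi$ have finite length, with $M=M(\pi)$.
\begin{parts}
\item Suppose that $M=\HH e_{k+1}M$. Then every primitive map from $D_S\pi$ to a finite length representation with cuspidal supports of the form $\rho'\nu^y\boxtimes\sigma'$, $y\in\R$, is zero.
\item If $\rho\cong\rho^\vee$, then $m'=m+1/2$.
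\item Suppose that $m'=0$, that $M$ is simple, $e_{k+1}M=0$ and $\dim e_kM=1$. Then the part of $(D_S\pi)^{\sigma'}$ on the line $\rho'$ is $L'_\pm$, where $\pm1$ is the scalar by which $t_{k+1}$ acts on $e_kM$.
\end{parts}
\end{prop}
\begin{proof}
\textbf{Step 1: two projective modules.}
Let $Z$ be the centre of $\HH$. Let $P^+$ be the $\HH$-module induced from the trivial character of the Weyl group for $\rho$ and the sign characters of the other Weyl groups. Its factor for $\rho$ is $\C[x_1,\dots,x_{k+1}]$. In type $B$ and in type $A$, respectively, put
\[
\Delta_a=\prod_{j\leq a}(x_j-m)\prod_{i<j\leq a}\big((x_j+1)^2-x_i^2\big),\qquad\Delta_a=\prod_{i<j\leq a}(x_j+1-x_i).
\]
A simple reflection of $W_a$ acts by $-1$ on one linear factor of $\Delta_a$, regarded as a vector in $P^+$, and commutes with the product of the other factors. So $\Delta_a$ transforms by the sign of $W_a$. A comparison of leading terms shows that it freely generates the sign-isotypic vectors over the $W_a$-invariant polynomials.

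Put $x=x_{k+1}$ and $y=x+1/2$. Then $e_kP^+$ is free on $\Delta_k$ over the polynomial ring $Z[y]/(A)$, where $A$ is given below. Let $P\cong\HH e_{k+1}$ be the submodule of $P^+$ generated by $\Delta_{k+1}$. We have $e_{k+1}P=e_{k+1}P^+\cong Z$ and $e_kP=B\,e_kP^+$, with $B=\Delta_{k+1}/\Delta_k$. In type $B$
\[
A(y)=\prod_{i\leq k+1}\big((y-\tfrac12)^2-x_i^2\big),\qquad B=(x-m)Q,\qquad Q=\prod_{i\leq k}\big((x+1)^2-x_i^2\big),
\]
and
\begin{equation}\label{eq:congruence}
A(-y)\equiv2yQ\mod A(y).
\end{equation}
In type $A$ we have $A(y)=\prod_i(y-\frac12-x_i)$ and $A(y+1)\equiv B$ mod $A(y)$.

\smallskip\noindent\textbf{Step 2: completion.}
Fix a real central character, with maximal ideal $\mf m\subset Z$ and completion $\hat Z$. Fix also $y_0\in\R$. Let $\mc R$ be the completion of $\hat Z[y]$ at $y=\pm y_0$ in type $B$, and at $y=y_0$ in type $A$. The ring $\bar{\mc R}=\mc R/(A)$ is a product of at most two regular local rings.

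Let $N$ be a finitely generated $\HH$-module. Apply $D_S$ to the representations corresponding to $N/\mf m^aN$, and divide by the powers of the maximal ideal of the Bernstein centre at $\rho'\nu^{y_0}\boxtimes\sigma'$. By Proposition \ref{prop:filtration} the quotients have finite length. Let $I(N)$ be the inverse limit of their Hecke algebra modules. As $\rho'$ is supercuspidal, only the top and bottom pieces of the filtration contribute. With Proposition \ref{prop:w} we get a natural exact sequence of $\mc R$-modules
\[
0\to e_{k+1}N\otimes_Z\mc R\to I(N)\to e_kN\otimes_{Z[y]}\mc R\to0 .
\]
In particular $I$ is exact. For $I=I(P^+)$ the sequence reads
\[
0\to\mc R\gamma\to I\to\bar{\mc R}\to0,
\]
with $\mc R\gamma$ free, and $I(P)$ is the inverse image of $B\bar{\mc R}$. Let $I^\circ\subset I$ be the submodule given by $D_S^\circ$. It contains $\gamma$. It lies in $I(P)$, because $P$ and $P^+$ have the same bottom pieces. A module as in (a) is a quotient of a sum of modules $P/\mf m^aP$. By \eqref{eq:primitive}, part (a) will follow if $I^\circ=I(P)$ for all $\mf m$ and $y_0$. In other words, we must show that
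\begin{equation}\label{eq:goal}
B\text{ annihilates }\bar I=I/I^\circ .
\end{equation}

\smallskip\noindent\textbf{Step 3: type $A$.}
Consider the summand of the Jacquet module on the line $\rho'^\vee$. It detects every nonzero representation with the given cuspidal support, and on it the exponent of the letter acts as $-y$. For a primitive quotient, it is a quotient of the twist by $\xi_0$ of the summand of $D_Sr_X\pi$ on the line $\rho^\vee$. The Bernstein centre of $G(V)$ acts on $r_X\pi$ through that of the Levi subgroup. Hence the exponent $x^\vee$ on the latter summand satisfies $\prod_i(x^\vee+x_i)=0$, an equation with coefficients in $Z$. Since $-y=x^\vee+1/2$, we find that $A(y+1)$ annihilates $\bar I$. This is \eqref{eq:goal}.

\smallskip\noindent\textbf{Step 4: type $B$, a first bound.}
Now $I^\circ=\mc R\gamma+\mc Rt\gamma$. So $\bar I=\bar{\mc R}/(g)$, where $g$ is the image of $t\gamma$, and $B$ divides $g$. The $\HH_1(m')$-module $\bar I$ is killed by $A(y)$. If $m'=0$, it is also killed by $tA(y)t=A(-y)$, and hence by $yQ$.

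Let $m'\neq0$. By \eqref{eq:phi}, $\bar I$ is killed by $\varphi A(y)\varphi=(m'^2-y^2)A(-y)$. We also have
\[
tA(y)=A(-y)t+m'\,\frac{A(y)-A(-y)}{y},
\]
and by \eqref{eq:congruence} the last fraction is $-2Q$ in $\bar{\mc R}$. Multiplying by $m'^2-y^2$, we see that
\begin{equation}\label{eq:bound}
g\text{ divides }(y-m')(y+m')Q .
\end{equation}

\smallskip\noindent\textbf{Step 5: generic quotients.}
We claim that $I$ has no quotient $M(L'_-)\otimes J$ in which $J$ is not a torsion $\hat Z$-module. Suppose that it has one. Take a family $\Pi$ as in Lemma \ref{lem:backward}, with a point that has central character $\mf m$. Its completion there corresponds to a finitely generated module $\hat N$ over $\hat\HH=\HH\otimes_Z\hat Z$, which is torsion-free over $\hat Z$. Over the fraction field of $\hat Z$ the algebra $\hat\HH$ becomes simple. So there is a map $\hat N\to P^+\otimes_Z\hat Z$ with torsion cokernel.

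It follows that the largest $L'_-$-isotypic quotient of $I(\hat N)$ is not torsion. Dividing by its torsion, we obtain $M(L'_-)\otimes J'$, with $J'$ nonzero and torsion-free over the completion of $R$. The resulting map $D_S\Pi\to L'_-\otimes J'$ has dense image, so it is nonzero. This contradicts Lemma \ref{lem:backward}, because $\sigma$ selects $L'_+$.

\smallskip\noindent\textbf{Step 6: removing the factor $y+m'$.}
Let $m'\neq0$ and $y_0=-m'$. Write $I=I_0\oplus I_1$ for the parts at $y_0$ and $-y_0$, and $\gamma=\gamma_0+\gamma_1$. We show that $y+m'$ does not divide $g$ in the factor of $\bar{\mc R}$ at $y_0$, which we may assume to be nonzero.

Via $y\mapsto-y$ we regard $I_1$ as a module over the factor of $\mc R$ at $y_0$. Localize at the prime ideal generated by $u=A(y)$ and $v=y+m'$. This gives a regular local ring $\mc R'$ of dimension two, with parameters $u,v$. By \eqref{eq:congruence}, $A(-y)$ is a unit in $\mc R'$. So after localization $I_1=\mc R'\gamma_1$, while $I_0/\mc R'\gamma_0\cong\mc R'/(u)$.

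The element $\varphi$ gives linear maps between $I_0$ and $I_1$, whose compositions are $v$ times a unit. As $v$ is injective on $I_0$, the map $\varphi$ identifies $I_0$ with an ideal of $\mc R'$, and $\varphi I_1$ with $(v)$. By inverting $v$, we see that $\gamma_0$ generates an ideal $(uv^i)$. This ideal contains $uI_0$, hence $uv$, so $i\leq1$.

If $i=0$, then $I_0/\varphi I_1$ contains $(u,v)/(v)$, which is not $\hat Z$-torsion. But $I/(I_1+\varphi I_1)$ is a quotient module on which $y=-m'$, so it is $L'_-$-isotypic. That contradicts Step 5. Therefore $i=1$. Then $uI_0\subset(uv)$, so $I_0=(v)=\varphi I_1\subset I^\circ$. Thus $\bar I$ vanishes at this prime, which means that $y+m'$ does not divide $g$.

With Step 4 we conclude that, for all $m'$, $\mf m$ and $y_0$,
\[
(y-m-\tfrac12)Q=B\ \text{ divides }\ g,\qquad g\ \text{ divides }\ (y-m')Q .
\]
Take $y_0=m+1/2$ and a central character with $m$ among its coordinates on the line $\rho$. Then $y-m-1/2$ is a prime element of a factor of $\bar{\mc R}$, so $m'=m+1/2$. This proves (b), for every self-dual $\rho$, since we can always choose $\mb n$ so large that $S$ exists. Now $(g)=(B)$ in all cases, which is \eqref{eq:goal}.

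\smallskip\noindent\textbf{Step 7: proof of (c).}
Let $m'=0$ and $y_0=0$, and let $\mf m$ annihilate $M$. We have $\bar I=\mc R/(A(y),A(-y))$. Put $N=P^+/(P+\mf mP^+)$. Then
\[
I(N)=\bar I/\mf m\bar I=\C[y]/(y^a),
\]
where $a$ is the order of vanishing of $A$ mod $\mf m$ at $y=0$. This is also the dimension of the part of $e_k(P^+/\mf mP^+)$ at $y=0$. As $P^+$ is faithful, $M$ is a constituent of $P^+/\mf mP^+$. Since $y=0$ on $e_kM$ by Proposition \ref{prop:minus}, it follows that $a>0$ and that $M$ is a constituent of $N$.

On $\C[y]/(y^a)$ we have the operator $t$ from the descent and the operator $t_{k+1}$ from Proposition \ref{prop:minus}. Both anticommute with $y$, and $M$ contributes one subquotient $(y^i)/(y^{i+1})$. So it suffices to show that both operators act by $+1$ modulo $y$. For $t_{k+1}$, note that $t_{k+1}\Delta_k$ lies in $e_kP^+$ and has the same leading term as $\Delta_k$. Hence it equals $\Delta_k$.

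Let $t$ act by $\delta=\pm1$ modulo $y$. Lift a generator to $z\in I$ with $tz=\delta z$. Then $z$ generates $I/\mc R\gamma$, and $A(y)z=b(y)\gamma$ for some $b\in\mc R$. Applying $t$ gives $\delta A(-y)z=b(-y)t\gamma$. In the domain $\bar{\mc R}$, the elements $A(-y)$ and $g$ generate the same nonzero ideal, so $b$ is a unit. Thus $I=\mc Rz$ is free, and $I/yI\cong M(L'_\delta)\otimes\hat Z$. By Step 5, $\delta=+1$.
\end{proof}

\subsection{Arbitrary descents}\

Let $\pi$ be irreducible with partial cuspidal support $\sigma$, and write $M=M(\pi)=\bigotimes_\rho M_\rho$. Let $M_\rho^-=e_{\kappa_\rho}M_\rho$ be the highest descent for the sign $\ep_\rho$. Put
\[
p(\mb k)=|\sigma|-|\sigma'|+2\sum\nolimits_\rho d_\rho k_\rho,\qquad\lambda=p\big((\kappa_\rho)_\rho\big).
\]
For the block $S$ of dimension $p\geq1$ in our tower we write $Y_p=(D_S\pi)^{\sigma'}$. We put $Y_p=0$ if $S$ does not embed in $V$.

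\begin{thm}\label{thm:descent}
We have $m'_\rho=m_\rho-\ep_\rho/2$ for all self-dual $\rho$. Moreover:
\begin{parts}
\item $Y_p\neq0$ if and only if $p\leq\lambda$.
\item If $\lambda\geq1$, then $\pi^-=Y_\lambda$ is irreducible and $M(\pi^-)\cong\bigotimes_\rho M_\rho^-$.
\item Let $p=\lambda-2j$ with $j\geq1$. Then $Y_p$ is a quotient of $\tau\rtimes\pi^-$, for a smooth $\GL_j(E)$-representation $\tau$.
\item For the same $p$, there are unitary supercuspidal $\GL_j(E)$-representations $\tau\not\cong\tau^\vee$, in infinitely many inertial classes, such that $\tau\rtimes\pi^-$ is an irreducible quotient of $Y_p$.
\end{parts}
\end{thm}
\begin{proof}
The first claim is Proposition \ref{prop:rankone}.b. Let $X\subset V'$ be such that $\sigma'$ is a representation of the classical factor of its Levi subgroup. The functor $r_X$ is faithful on representations with partial cuspidal support $\sigma'$. By Proposition \ref{prop:w}, the part of the top piece of $r_XY_p$ on the lines $\rho'$ has Hecke algebra module
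\begin{equation}\label{eq:top}
\bigoplus\nolimits_{p(\mb k)=p}e_{\mb k}M .
\end{equation}
Here $\bigotimes_\rho\HH^A_{n_\rho-k_\rho}$ acts through the last variables, shifted by $1/2$.

(a) In the same way, the $j$-th piece in Proposition \ref{prop:filtration} is nonzero if and only if $e_{\mb k}M\neq0$ for some $\mb k$ with $p(\mb k)=p+2j$. Finally $e_{\mb k}M\neq0$ if and only if $k_\rho\leq\kappa_\rho$ for all $\rho$.

(b) We prove more generally the following. Let $\pi$ have finite length and satisfy $Y_{p+2j}=0$ for all $j\geq1$. Then $Y_p$ has finite length, and $M(Y_p)$ has the same class as \eqref{eq:top}, with the module structure of Proposition \ref{prop:minus}. For irreducible $\pi$ and $p=\lambda$ that module is simple, so this suffices.

Under this hypothesis only the top pieces of the filtrations are nonzero. So $Y_p$ has finite length, its formation commutes with Jacquet functors, and the hypothesis passes to constituents of Jacquet modules. By Lemma \ref{lem:K0}.a we may therefore assume that $\pi$ is irreducible and that $n_\rho-\kappa_\rho\leq1$ for all $\rho$. The two modules have the same weights by \eqref{eq:top}. The class of an $\HH_1$-module is determined by its weights, except for $\HH_1(0)$ at the weight $0$. For each line where this exception occurs, we remove the letters of the other lines by a Jacquet functor and apply Proposition \ref{prop:rankone}.c to the constituents. It shows that the generator $t$ for that line acts on both modules by the same scalar. So the classes agree.

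(c) Let $p<\lambda$, and let $\bar Y$ be the largest primitive quotient of $Y_p$. We claim that $\bar Y=0$. It has finite length, and its Hecke algebra module is a quotient of \eqref{eq:top}, compatibly with the algebras of type $A$. Consider a nonzero summand $e_{\mb k}M$. As $p(\mb k)<\lambda$, there is a line $\rho$ with $k=k_\rho<\kappa_\rho$. Let $\mb k^+$ be obtained by raising $k_\rho$ by one, and let $\HH_{\mb k^+}\subset\HH$ be the corresponding subalgebra.

Remove from $\bar Y$, by a Jacquet functor, all letters except one in the line $\rho'$. We obtain a primitive map from the descent of the representation with module $M|_{\HH_{\mb k^+}}$. By Proposition \ref{prop:rankone}.a, it vanishes on the descent of the subrepresentation with module $\HH_{\mb k^+}e_{\mb k^+}M$. So the kernel of $e_{\mb k}M\to M(\bar Y)$ contains $x_{k+1}^ae_{\mb k^+}M$ for all $a$. This kernel is stable under the transpositions $s_{k+1,j}$ with $j>k$.

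Since $M_\rho$ is simple and $k<\kappa_\rho$, it is generated by $e_{k+1}M_\rho$. Lemma \ref{lem:PBW}.a, with $X_j=s_{k+1,j}x_{k+1}s_{k+1,j}$, now gives
\[
e_{\mb k}M=\sum\nolimits_{j>k,\,a\geq0}s_{k+1,j}\,x_{k+1}^a\,e_{\mb k^+}M .
\]
Hence $\bar Y=0$. By \eqref{eq:primitive}, $Y_p$ is a quotient of $\bigoplus_{i\geq1}\tau_i\rtimes Y_{p+2i}$ for certain smooth $\GL_i(E)$-representations $\tau_i$. Now (c) follows by descending induction on $p$.

(d) Take $\tau\not\cong\tau^\vee$ such that $(\eta\circ\det)^{-1}\tau$ is not an unramified twist of a letter of $\pi$ or of its dual. There are infinitely many such inertial classes. Only the bottom piece $\Gamma_j\boxtimes\pi^-$ contributes to the Bernstein component of $\tau$ in the Jacquet module of $Y_p$. By Frobenius reciprocity there is a nonzero map $Y_p\to\tau\rtimes\pi^-$. The target is irreducible by Theorem \ref{thm:Hecke}.
\end{proof}

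\section{Wavefront sets}\label{sec:WF}

\subsection{Chains of supercuspidal representations}\

Let $V=S_1\perp\cdots\perp S_r$ be a sum of blocks, of dimensions $\mb p=(p_1,\dots,p_r)$, and put $V_i=S_{i+1}\perp\cdots\perp S_r$. A \emph{chain} starting at $\sigma$ is a sequence $\mb s=(\sigma_0=\sigma,\sigma_1,\dots,\sigma_r)$ such that:
\begin{itemize}
\item $\sigma_i$ is a supercuspidal representation in the Witt tower of $G(V_i)$;
\item $\sigma_{i-1}$ and $\sigma_i$ are linked for the tower of $S_i$;
\item $|\sigma_r|=0$.
\end{itemize}
The numbers $|\sigma_i|$ need not decrease.

We follow each line $\rho$ along the chain, twisting it by the character $\eta$ at every step. For self-dual $\rho$, start with a labelling $L_\pm$ for $\sigma_0$. Let $\ep_{\rho,i}$ be the label of the constituent for $\sigma_{i-1}$ that is selected by $\sigma_i$, and label the constituents for $\sigma_i$ by \eqref{eq:label}. Thus
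\begin{equation}\label{eq:signs}
\ep_{\rho,i+1}=-\ep_{\rho,i}\iff\sigma_{i-1}\text{ and }\sigma_{i+1}\text{ select the same constituent for }\sigma_i .
\end{equation}
This completes the definitions \eqref{eq:lambda} and \eqref{eq:N}. They do not depend on the initial labelling, because changing it reverses all the signs and also replaces $t$ by $-t$.

Let $D^{\mb s}\pi$ be the summand of $D_{S_r}\cdots D_{S_1}\pi$ obtained by taking the part with partial cuspidal support $\sigma_i$ after the $i$-th descent. This is an exact functor which commutes with direct sums. For irreducible $\pi$ with partial cuspidal support $\sigma$ we have
\begin{equation}\label{eq:sum}
D_{S_r}\cdots D_{S_1}\pi=\bigoplus\nolimits_{\mb s}D^{\mb s}\pi .
\end{equation}
Indeed, if $\sigma_{i-1}$ and $\sigma_i$ are not linked, then the functor $w$ for $\sigma_i$ kills the families $\Pi$ over $\sigma_{i-1}$ by the proof of Lemma \ref{lem:constant}. These families generate the category, so by Proposition \ref{prop:filtration} such a step contributes nothing.

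\begin{thm}\label{thm:whittaker}
Let $\pi$ be irreducible with partial cuspidal support $\sigma$, and let $\mb s$ be a chain starting at $\sigma$. For any order of the blocks,
\[
\dim D^{\mb s}\pi=\begin{cases}
1&\text{if }\lambda(\pi,\mb s)=\mb p,\\
\infty&\text{if }\lambda(\pi,\mb s)>\mb p,\\
0&\text{otherwise.}
\end{cases}
\]
In particular Theorem \ref{thm:B} holds.
\end{thm}
\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Write $\lambda=\lambda(\pi,\mb s)$, $\mb s'=(\sigma_1,\dots,\sigma_r)$, $\mb p'=(p_2,\dots,p_r)$ and $Y=(D_{S_1}\pi)^{\sigma_1}$. The number $\lambda_1$ is the one in Theorem \ref{thm:descent}. If $\lambda_1<p_1$, then $Y=0$ and we are done. Otherwise $\pi^-$ exists. By Theorem \ref{thm:descent}.b and Lemma \ref{lem:width}, formula \eqref{eq:lambda} gives
\[
\lambda(\pi^-,\mb s')=(\lambda_2,\dots,\lambda_r).
\]
If $\lambda_1=p_1$, then $Y=\pi^-$ and the induction hypothesis applies.

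Suppose that $\lambda_1=p_1+2j$ with $j\geq1$. Then $r\geq2$, because $\lambda_1\leq\dim V$. Put $\lambda'=(\lambda_2+2j,\lambda_3,\dots,\lambda_r)$, so that $\lambda>\mb p$ if and only if $\lambda'\geq\mb p'$. Each quotient $\tau\rtimes\pi^-$ from Theorem \ref{thm:descent}.d has $\lambda(\tau\rtimes\pi^-,\mb s')=\lambda'$. If $\lambda'\geq\mb p'$, then $D^{\mb s'}$ is nonzero on all these quotients, and $D^{\mb s'}Y$ has infinite dimension.

Now suppose that $\lambda'\not\geq\mb p'$. Let $\tau$ be any product of letters of total degree $j$. By \eqref{eq:Mackey}, every constituent $\pi'$ of $\tau\rtimes\pi^-$ has $\lambda(\pi',\mb s')\leq\lambda'$. So $D^{\mb s'}(\tau\rtimes\pi^-)=0$ by induction. Let $\Pi$ be the family of all unramified twists of the letters of $\tau$, over its coordinate ring $R$. Then $D^{\mb s'}(\Pi\rtimes\pi^-)$ is a countably generated torsion-free $R$-module, and all its fibres are zero. By \eqref{eq:general} it is zero. The families $\Pi$ generate the category of smooth $\GL_j(E)$-representations, so Theorem \ref{thm:descent}.c yields $D^{\mb s'}Y=0$.

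Theorem \ref{thm:B} follows from this, \eqref{eq:sum} and Lemma \ref{lem:stages}.
\end{proof}

\begin{thm}\label{thm:WF}
Let $\pi$ be an irreducible smooth $G(V)$-representation. Then $\WF(\pi)$ is the set of maximal elements of $\{\mc O:N_{\mc O}(\pi)\neq0\}$, and $c_{\mc O}(\pi)=N_{\mc O}(\pi)$ for all $\mc O\in\WF(\pi)$. This holds for any choice of decompositions of the orbits in blocks of weakly decreasing dimensions.
\end{thm}
\begin{proof}
An orbit $\mc O$ has a representative $f$ in the Lie algebra of a Levi subgroup $\GL_{q_1}(E)\times\cdots\times\GL_{q_l}(E)\times G(V_0)$, which is regular in the general linear factors and is a sum of blocks $S_1,\dots,S_r$ on $V_0$. Let $\mc O_0$ be the orbit of the latter. Let $\pi_0$ be the finite length $G(V_0)$-representation obtained from the Jacquet module of $\pi$ by taking Whittaker coinvariants in the general linear factors. Add to the neutral cocharacter of $f$ a sufficiently dominant central cocharacter of this Levi subgroup. For the resulting $h$ we have
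\[
\Wh_{h,f}(\pi)\cong\Wh_{\mc O_0}(\pi_0).
\]

For general linear groups, the dimension of the Whittaker coinvariants is the multiplicity of the sign character in the Hecke algebra module. Indeed, both are 1 on every product of generalized Steinberg representations. In type $B$ we have
\[
\ind_{\mf S_a}^{W_a}\sgn=\bigoplus\nolimits_{k'+k''=a}\ind_{W_{k'}\times W_{k''}}^{W_a}(\sgn_+\boxtimes\sgn_-).
\]
In type $A$ the same sum over $k'+k''=a$ arises from the letters in $\rho$ and in $\rho^\vee$, as noted after Theorem \ref{thm:Hecke}. It follows that $N_{\mc O}(\pi)=\sum_{\pi'}N_{\mc O_0}(\pi')$, summed over the constituents $\pi'$ of $\pi_0$ with multiplicities.

Consider the contribution of one chain $\mb s$ to $N_{\mc O_0}(\pi')$. By the definition of $b_i$, it vanishes unless $\lambda(\pi',\mb s)\geq\mb p$. If $\lambda(\pi',\mb s)=\mb p$, then only the array with $k_{\rho,1}+\cdots+k_{\rho,i}=b_i(M(\pi')_\rho)$ for all $\rho,i$ can contribute. By Lemma \ref{lem:width} it contributes 1. So Theorem \ref{thm:whittaker} shows:
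\begin{enumerate}[(i)]
\item if $N_{\mc O}(\pi)\neq0$, then $\Wh_{h,f}(\pi)\neq0$;
\item if $\Wh_{h,f}(\pi)$ has finite dimension, then that dimension is $N_{\mc O}(\pi)$.
\end{enumerate}
By (ii) and Theorem \ref{thm:MW}.b, $N_{\mc O}(\pi)=c_{\mc O}(\pi)\neq0$ for $\mc O\in\WF(\pi)$. By (i) and Theorem \ref{thm:MW}.a, every orbit with $N_{\mc O}(\pi)\neq0$ lies in the closure of an orbit in $\WF(\pi)$.
\end{proof}

\subsection{Interpretation with Langlands parameters}\label{par:parameters}\

All terms of \eqref{eq:N} can be read off from enhanced $L$-parameters. A supercuspidal representation corresponds to a set of Jordan blocks without holes, with an alternated character, see \cite[\S2]{AMS} for the linear groups. By Theorem \ref{thm:GGP}.c, a chain is a sequence of such data in which every pair of neighbours satisfies the root number conditions.

By Theorem \ref{thm:descent}, the reducibility points $m_i$ of a self-dual line along a chain satisfy $m_i=m_{i-1}-\ep_{\rho,i}/2$. Here $2|m_i|-1$ is the size of the largest Jordan block of $\sigma_i$ on that line, with the usual conventions when there are none. So the Jordan blocks determine the next sign, except when $m_i=0$. In that case it is decided by the root numbers in \eqref{eq:signs}.

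By \cite{AMS}, and \cite{HeWu} in the metaplectic case, $M(\pi)$ is the geometric module attached to the enhanced parameter of $\pi$. Its class is an integral combination of standard modules. The coefficients are obtained by inverting a matrix of multiplicities in local intersection cohomology. On a standard module the Weyl group acts by a generalized Springer representation, up to the usual sign twist \cite{Lus2,AMS2}. This gives the multiplicities in \eqref{eq:N}.

\medskip\noindent\textbf{Example.}
Let $V$ be a split quadratic space of dimension 5, let $\sigma$ be the trivial representation of $\rO_1$ and let $\rho$ be the trivial character. We take for $L_+$ the trivial representation of $\rO_3$, so $m_\rho=-1/2$. Let $\pi$ correspond to the character of $\HH_2(-1/2)$ with $t=1$ and $s_1=-1$. It is the non-generic constituent of $\mathrm{St}_{\GL_2}\rtimes\sigma$. We have $b_1=2$ if $\sigma_1$ selects $L_+$, and $b_1=0$ otherwise.

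If $|\sigma_1|=0$, then $\sigma_1$ selects the Steinberg representation and $\lambda_1=1$. If $|\sigma_1|\geq4$, then $\lambda_1\leq1$. If $|\sigma_1|=2$, then $\sigma_1$ is a representation of an anisotropic $\rO_2$, and it selects $L_+$ exactly when it is trivial. In that case $\lambda_1=3$, and there is a unique continuation with $\lambda=(3,1,1)$. Hence the orbits of maximal dimension in $\WF(\pi)$ are those of type $(3,1,1)$ whose complementary plane is anisotropic, and each has $c_{\mc O}(\pi)=1$.

\end{document}
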